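\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\newtheorem{conjecture}{Conjecture}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\Aut}{\mathrm{Aut}}

\title{Cut rank and factorial growth rates of $\omega$-categorical structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be any $\omega$-categorical structure, and let $f_M(n)$ count the orbits of $\Aut(M)$ on $n$-sets. We show that either $f_M(n)$ agrees with $(n!)^{d-1}$ up to a factor $(\log n)^{O(n)}$ for an integer $d\geq 1$, or $f_M(n)$ outgrows every power of $n!$ and is infinitely often at least $(n!)^{c\log n}$. So the factorial part of the spectrum of growth rates is indexed by the integers, and is followed by a gap. The integer $d$ is a variant of dp-rank, and the maximum number of types over $n$ points is $\Theta(n^d)$. Nothing is assumed about the language or the stability of $M$.
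\end{abstract}

\maketitle

\section{Introduction}

The \emph{growth rate} $f_M(n)$ of an $\omega$-categorical structure $M$ is the number of orbits of $\Aut(M)$ on sets of size $n$. Equivalently, it is the orbit-counting sequence of an oligomorphic permutation group. Cameron observed that the known sequences are very regular and fall into a few ranges, such as polynomial, exponential and factorial. He asked whether this regularity is forced and which rates occur in each range \cite{Cam,Cam2}.

The bottom of the spectrum is now understood. Falque and Thi\'ery \cite{FT} settled the polynomial range. Braunfeld \cite{Bra}, building on work of Simon \cite{Sim1}, described all the slower than exponential rates, and Bodor \cite{Bod} continued up to $2^n$. Higher up, there are two main results. Braunfeld and Laskowski \cite{BL} showed that if $M$ is not monadically NIP, then $f_M(n)$ is at least $\lfloor n/k\rfloor!$ for some $k$. For $M$ homogeneous in a finite relational language, Macpherson \cite{Mac} found a gap according to whether $M$ is NIP. In the form given in \cite[\S1]{Sim2}, $f_M(n)$ is either at most $2^{O(n\log n)}$ or at least $2^{\Omega(n^2)}$.

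These results do not say which factorial rates occur. Nor do they say whether, for arbitrary oligomorphic groups, a gap follows the factorial range. Our main theorem answers both questions in terms of the \emph{cut rank} of $M$, a variant of dp-rank given in Definition~\ref{def:cut}.

\begin{theorem}\label{thm:growth}
There is an absolute constant $c>0$ such that every $\omega$-categorical structure $M$ satisfies one of the following.
\begin{enumerate}
\item $M$ has finite cut rank $d\geq 1$, and for some constant $C$,
\[
\frac{(n!)^{d-1}}{(C\log n)^{dn}}\;\leq\; f_M(n)\;\leq\; C^n\,(n!)^{d-1}.
\]
\item $M$ has infinite cut rank, $f_M(n)>(n!)^k$ for every $k$, and $f_M(n)\geq (n!)^{c\log n}$ for infinitely many $n$. If $M$ is stable, then $f_M(n)\geq 2^{n^{1+c}}$ for infinitely many $n$.
\end{enumerate}
Every $d$ occurs, and for $d\geq2$ each of the two bounds in \textup{(1)} is attained up to an exponential factor.
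\end{theorem}

\begin{corollary}
For every $\omega$-categorical $M$, the limit of $\log f_M(n)/(n\log n)$ exists and is either an integer or $\infty$. If $\log f_M(n)=o(n\log^2 n)$, then the limit is finite.
\end{corollary}

General hereditary classes have no such rigidity. Already for graphs, speeds in this range can oscillate \cite{BBW}.

Theorem~\ref{thm:growth} comes from a statement about types. Let $s(n)$ be the maximum number of complete $1$-types over a set of at most $n$ elements. When $M$ has quantifier elimination in a finite relational language, the Sauer--Shelah lemma shows that $s(n)$ is either polynomially bounded or at least exponential. In general there is no bound on the arity of the relations involved, and that lemma does not apply.

\begin{theorem}\label{thm:types}
There is an absolute constant $c>0$ such that every $\omega$-categorical structure $M$ satisfies one of the following.
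\begin{enumerate}
\item $M$ has finite cut rank $d\geq 1$, and $s(n)=\Theta(n^d)$.
\item $M$ has infinite cut rank, $s(n)>n^k$ for every $k$, and $s(n)\geq n^{c\log n}$ for infinitely many $n$. If $M$ is stable, then $s(n)\geq 2^{n^{c}}$ for infinitely many $n$.
\end{enumerate}
\end{theorem}

The first of these ranks is a familiar dividing line: cut rank $1$ is monadic NIP. So the characterization of exponential growth conjectured in \cite[\S6]{Bra} is the case $d=1$ of Theorem~\ref{thm:growth} (Corollary~\ref{cor:mnip}). A related almost linear bound on types in monadically NIP graph classes is proved in \cite{DMMPT}.

The proof of Theorem~\ref{thm:types} has two parts. First, we view the definable subsets of $M$ as a vector space and differentiate it repeatedly, each time trading one parameter for an indiscernible sequence. The model for this is the use of shifts to prove polynomial growth of FI-modules \cite{CEFN}, with Neumann's lemma supplying the conjugates we need. The process ends with sets that are algebraic over indiscernible sequences alone. If these sets need only boundedly many parameters, then $s(n)=\Theta(n^d)$. Second, if they need unboundedly many, an exchange argument between two sequences through the same points produces many types. Counting types by locating cuts in indiscernible sequences is a standard idea; see \cite{GH} and \cite[Chapters 3--4]{Sim3}. The passage from types to $n$-sets uses a version of lexicographic breadth-first search \cite{RTL}.

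\subsection{Conventions and notation}
Throughout, $M$ is a countably infinite $\omega$-categorical structure, and we work in a monster model $\CC$ of its theory. Definable sets may use parameters, and are identified with their canonical parameters in $\CC^{\mathrm{eq}}$. An \emph{element} is a singleton of the home sort.

We write $s_\ell(n)$ for the maximum number of $\ell$-types over a set of at most $n$ elements. Thus $s=s_1$ and $s_\ell(n)\leq s(n+\ell-1)^\ell$. Logarithms have base $2$. A bound on $f_M(n)$ or $s(n)$ is asserted for all large $n$ unless we say otherwise.

\section{Cut rank}

In this section, we define the cut rank and show that cuts give rise to types. We keep track of the number of parameters used, since it determines the size of the gap in Theorem~\ref{thm:types}.

\begin{definition}
A \emph{$k$-array over $C$} is a family $\II=(I_1,\dots,I_k)$ of sequences of elements $I_t=(a^t_i)_{i\in\Q}$ that are mutually indiscernible over $C$. We call $a^t_i$ the \emph{term} in \emph{position} $(t,i)$.

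The group $\Gamma_k=\Aut(\Q,<)^k$ acts on positions. Each of its elements is induced by an automorphism of $\CC$ over $C$, so $\Gamma_k$ also acts on formulas with parameters from $C\II$. For a tuple $x$, let $\tp_N(x/C\II)$ consist of the formulas true of $x$ whose parameters are elements of $C$ together with at most $N$ terms of $\II$.
\end{definition}

\begin{definition}\label{def:cut}
The tuple $x$ \emph{$N$-cuts} $I_t$ if $\tp_N(x/C\II)$ is not fixed by the $t$-th factor of $\Gamma_k$. It \emph{cuts} $I_t$ if this holds for some $N$, that is, if $I_t$ is not indiscernible over $Cx\cup\bigcup_{u\neq t}I_u$.

We say $x$ \emph{makes $k$ cuts within $N$} if $k\leq N$ and there is a $k$-array, over a set of at most $N$ elements, each of whose sequences is $N$-cut by $x$. It \emph{makes $k$ cuts} if this holds for some $N$. The \emph{cut rank} of $M$ is the supremum of those $k$ such that some element makes $k$ cuts.
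\end{definition}

The essential difference from dp-rank is that the other sequences may be used as parameters when detecting a cut.

\begin{example}
A pure set and $(\Q,<)$ have cut rank $1$, and the generic structure with $d$ linear orders has cut rank $d$. An infinite vector space over $\F_2$ is dp-minimal but has infinite cut rank: if the terms of $\II$ are linearly independent, then $a^1_0+\dots+a^k_0$ cuts every $I_t$.
\end{example}

\begin{lemma}\label{lem:add}
If $M$ has cut rank $d<\infty$, then an $\ell$-tuple makes at most $\ell d$ cuts.
\end{lemma}

\begin{proof}
A cut is witnessed by finitely many parameters, so we may allow arrays over infinite sets. Suppose $(x_1,x')$ cuts every sequence of an array over $C$, where $x_1$ is an element. Then $x_1$ cuts at most $d$ of the sequences. The others are mutually indiscernible over the union of $Cx_1$ and those that $x_1$ cuts, and over this base each is cut by $x'$. Now induct on $\ell$.
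\end{proof}

\begin{lemma}\label{lem:count}
If an $\ell$-tuple makes $k$ cuts within $N$, then $s_\ell(7N^2m)\geq m^k$ for every $m\geq N^2$. In particular, $s_\ell(n)=\Omega(n^k)$.
\end{lemma}

\begin{proof}
Let $x$, $\II$ and $C$ be witnesses. For each $t$, choose a formula in $\tp_N(x/C\II)$ and a translate of it by the $t$-th factor of $\Gamma_k$ that is false of $x$. Let $F$ be the set of positions occurring in these $2k$ formulas, so $|F|\leq 2kN$. By Ramsey's theorem and compactness, we may change the terms outside $F$, preserving the type of $\II$ over $C$, so that the open intervals left by $F$ are mutually indiscernible over $Cx$ and the terms in $F$. Then $x$ still $N$-cuts each $I_t$, and $p=\tp_N(x/C\II)$ is fixed by the pointwise stabilizer $\Gamma_F$ of $F$. Call a finite set of positions a \emph{support} of $p$ if its pointwise stabilizer fixes $p$.

If $F'$ and $F''$ are supports and $q\in F'\setminus F''$, then $F'\setminus\{q\}$ is a support. Indeed, let $\sigma$ fix $F'\setminus\{q\}$ pointwise. We can bring $\sigma q$ close to $q$ by an element of $\Gamma_{F'}$, and then onto $q$ by an element of $\Gamma_{F''}$ that moves only points near $q$. Hence $\sigma\in\langle\Gamma_{F'},\Gamma_{F''}\rangle$. It follows that $p$ has a least support $F^*\subseteq F$. This contains a position from every sequence, and the least support of $\sigma p$ is $\sigma F^*$.

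For $\bar u\in\{1,\dots,m\}^k$, choose $\sigma_{\bar u}\in\Gamma_k$ sending the part of $F^*$ in the $t$-th sequence to consecutive multiples of $N+1$, starting at $u_t(N+1)$. The $m^k$ partial types $\sigma_{\bar u}p$ have different least supports, so any two of them disagree on a formula with at most $N$ terms. By an element of $\Gamma_k$ fixing both supports, we can move these terms to integer indices between $1$ and $(N+1)(m+2kN)$. So there are $m^k$ distinct types over a set of size at most
\[
N+k(N+1)(m+2kN)\leq 7N^2m. \qedhere
\]
\end{proof}

\section{Frames}

In this section, we prove the upper bound on the number of types, under a finiteness hypothesis that will be analyzed in the next section.

Let $W$ be the $\F_2$-vector space of definable subsets of $\CC$, with symmetric difference as addition. For a small set $B$, let $W(B)$ be the subspace of sets that are algebraic over $B$, meaning that they have finitely many conjugates over $B$.

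If $v\in W(B)$, then lying in the same conjugates of $v$ is a $B$-definable equivalence relation with finitely many classes, and $v$ is a union of classes. For finite $B$ there are only finitely many such relations, so $W(B)$ is finite. It contains every $B$-definable set, so
\[
s(n)\;\leq\; g(n):=\max_{|B|\leq n}\dim W(B)\;<\;\infty .
\]
The reason for using algebraic rather than definable sets is the following lemma.

\begin{lemma}[Neumann \cite{Neu}]\label{lem:neumann}
Let a group $H$ act on a set, and let $X$ and $Y$ be finite subsets. If every point of $X$ has infinite orbit, then $hX\cap Y=\emptyset$ for some $h\in H$.
\end{lemma}

A \emph{box} is a product of $k$ nondegenerate closed intervals with rational endpoints. The group $\Gamma_k$ acts transitively on boxes. When $k=0$, there is exactly one box.

\begin{definition}
Let $C$ be finite. A \emph{$k$-frame over $C$} consists of a $k$-array $\II$ over $C$, a finite-dimensional $\F_2$-vector space $U$, and an injective linear map $\lambda_\beta\colon U\to W(C\II)$ for each box $\beta$, satisfying the following.
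\begin{enumerate}
\item[(F1)] Each $\sigma\in\Gamma_k$ is induced by an automorphism over $C$ that sends $\lambda_\beta(u)$ to $\lambda_{\sigma\beta}(u)$ for all $\beta$ and $u$.
\item[(F2)] If subdividing one side of $\beta$ gives the two boxes $\beta'$ and $\beta''$, then $\lambda_\beta=\lambda_{\beta'}+\lambda_{\beta''}$.
\end{enumerate}
The \emph{dimension} of the frame is $\dim U$.
\end{definition}

\begin{example}
A $0$-frame over $C$ is essentially a subspace of $W(C)$. In the generic structure with two linear orders, the half-open rectangles
\[
\{x : a^1_i<_1x\leq_1a^1_{i'},\ a^2_j<_2x\leq_2a^2_{j'}\}
\]
give a $2$-frame of dimension one over $\emptyset$, for a suitable array.
\end{example}

The next lemma is the differentiation step.

\begin{lemma}\label{lem:derive}
Suppose $|C|=n$ and there is a $k$-frame of dimension $D$ over $C$. Then $D=D_0+D_1+\dots+D_n$, where $D_0$ is the dimension of a $k$-frame over $\emptyset$, and every other $D_j$ is the dimension of a $(k+1)$-frame over a proper subset of $C$.
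\end{lemma}

\begin{proof}
Write $C=\{c_1,\dots,c_n\}$ and $C_j=\{c_1,\dots,c_j\}$. Let $U_j=\lambda_\beta^{-1}(W(C_j\II))$, which by (F1) does not depend on $\beta$. Then $U_0\subseteq\dots\subseteq U_n=U$, and restricting to $U_0$ gives a $k$-frame over $\emptyset$. Fix $j\geq1$ and a complement $U'$ of $U_{j-1}$ in $U_j$. We build a $(k+1)$-frame over $C_{j-1}$ with space $U'$.

We claim there are a $k$-array $\II'$, elements $b_l$, and maps $\lambda^l_\beta\colon U'\to W$, for $l\in\Q$, with the following properties.
\begin{enumerate}
\item[(a)] For each $l$, the families $(\II',b_l,(\lambda^l_\beta(u))_{\beta,u})$ and $(\II,c_j,(\lambda_\beta(u))_{\beta,u})$ have the same type over $C_{j-1}$. Here $u$ ranges over $U'$.
\item[(b)] $\lambda^l_\beta(u)\neq\lambda^{l'}_\beta(u)$ whenever $u\neq 0$ and $l\neq l'$.
\item[(c)] The type of the whole family over $C_{j-1}$ is invariant under $\Gamma_{k+1}$, where the last factor acts on the index $l$.
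\end{enumerate}
By compactness, it is enough to satisfy finitely many of these conditions. Let $H=\Aut(\CC/C_{j-1}\II)$, fix a large integer $m$, and let $X$ be the finite set of all $\lambda_\beta(u)$ such that $0\neq u\in U'$ and $\beta$ has its corners in $\{1,\dots,m\}^k$. As $U'\cap U_{j-1}=0$, every member of $X$ has infinite $H$-orbit. By Lemma~\ref{lem:neumann}, there are $h_1,\dots,h_m\in H$ such that the sets $h_lX$ are pairwise disjoint. Put $b_l=h_lc_j$ and $\lambda^l_\beta=h_l\circ\lambda_\beta$ on $U'$.

This gives a family indexed by the grid $\{1,\dots,m\}^{k+1}$. It satisfies (a) and (b), and by (F1) so does each subgrid after an order-preserving reindexing. Given finitely many formulas, the product Ramsey theorem \cite[\S5.1]{GRS} provides, for large $m$, a subgrid of any prescribed size on which their truth values depend only on the order of the indices in each coordinate. This proves the claim.

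Now add $(b_l)_{l\in\Q}$ to $\II'$ as a new sequence, and put
\[
\lambda'_{\beta\times[l,l']}=\lambda^l_\beta+\lambda^{l'}_\beta .
\]
By (a), these maps are linear, take values algebraic over $C_{j-1}$ and the new array, and satisfy (F2) in the first $k$ coordinates. In the last coordinate, (F2) is immediate. The maps are injective by (b), and (F1) follows from (c).
\end{proof}

Lemma~\ref{lem:derive} reduces the count to frames over $\emptyset$. We measure these by the number of terms they need.

\begin{definition}
Consider a $k$-frame of dimension one over $\emptyset$, and let $v_\beta$ be the nonzero set in the image of $\lambda_\beta$. A \emph{carrier} is a finite set $S$ of positions, containing $(t,0)$ and $(t,1)$ for every $t$, such that $v_{[0,1]^k}$ is algebraic over the terms in $S$. The \emph{size} of the frame is the least cardinality of a carrier, so it is at least $2k$.

We say $M$ has \emph{bounded frames} if there is one bound on the sizes of all such frames, for all $k$.
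\end{definition}

\begin{proposition}\label{prop:bounded}
Suppose $M$ has bounded frames, and let $e$ be the largest integer for which there is an $e$-frame of positive dimension over $\emptyset$. Then $g(n)=O(n^e)$.
\end{proposition}

\begin{proof}
Let $R$ bound the sizes, so $e\leq R/2$. Given a $k$-frame over $\emptyset$, fix a set $S^*$ of positions that contains, in each sequence, the indices $0$ and $1$ and $R$ indices from each of $(-\infty,0)$, $(0,1)$ and $(1,\infty)$. For nonzero $u$, the frame obtained by restricting to the span of $u$ has a carrier of cardinality at most $R$. By (F1), we can move this carrier into $S^*$ while fixing $\lambda_{[0,1]^k}(u)$. So the whole image of $\lambda_{[0,1]^k}$ is algebraic over the terms in $S^*$. Hence every frame over $\emptyset$ has dimension at most $K=g(e(3R+2))$.

Let $\mu_k(n)$ be the supremum of the dimensions of $k$-frames over sets of at most $n$ elements. By Lemma~\ref{lem:derive} and induction on $n$, we have $\mu_k(n)=0$ for all $k>e$. The same lemma gives $\mu_k(n)\leq K+n\,\mu_{k+1}(n)$. Therefore
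\[
g(n)=\mu_0(n)\leq K(1+n+\dots+n^e). \qedhere
\]
\end{proof}

\section{From polynomial to quasi-polynomial}

In this section, we prove Theorem~\ref{thm:types}. We show that a frame of large size produces many cuts, either because it has many sequences or because it needs many terms from one of them.

The first lemma handles frames with many sequences. Some care is needed, since the sets in a frame are only algebraic over the array and so may not be detected by types over it.

\begin{lemma}\label{lem:many}
Suppose there is a $k$-frame of dimension one and size $n$ over $\emptyset$, with $k\geq1$. For every $m\geq1$, either some element makes $k$ cuts within $2mn$, or some pair makes $m$ cuts within $2mn$.
\end{lemma}

\begin{proof}
Let $S$ be a carrier of cardinality $n$, and choose $x\in v_{[0,1]^k}$. If $x$ $2mn$-cuts every sequence, we are done. So suppose it does not $2mn$-cut $I_1$, say. Let $P$ be the set of realizations of $\tp_{2mn}(x/\II)$. Then $P$ is preserved by every automorphism inducing an element of the first factor of $\Gamma_k$.

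Let $S_1\subset\Q$ be the part of $S$ in the first sequence, and let $B$ be the set of terms in the rest of $S$. Choose order embeddings $e_q\colon S_1\to\Q$, for $q\in\Q$, with $e_q(S_1)<e_{q'}(S_1)$ whenever $q<q'$. Let $b_q$ be the tuple of terms of $I_1$ indexed by $e_q(S_1)$. Write $v_{i,i'}$ for $v_{[i,i']\times[0,1]^{k-1}}$, and put $w_q=v_{e_q(0),e_q(1)}$. By (F1), $w_q\in W(Bb_q)$.

The sets $w_q\cap P$ are pairwise distinct. Otherwise (F1) gives $v_{i,i'}\cap P=v_{j,j'}\cap P$ whenever $i<i'<j<j'$, so all the sets $v_{i,i'}\cap P$ coincide. Then they are empty by (F2), although $x\in v_{0,1}\cap P$.

Let $E_q$ be the equivalence relation of lying in the same members of $W(Bb_q)$. It has finitely many classes, and is defined from $b_q$ by a formula over $B$ that does not depend on $q$. Fix $q\in\{1,\dots,2m\}$, and let $E^*$ be the intersection of the $E_j$ with $j\in\{1,\dots,2m\}\setminus\{q\}$. Only finitely many subsets of $P$ are unions of classes of $E^*|_P$. So for some $q'\in(q-1,q+1)$, the set $w_{q'}\cap P$ is not such a union. Moving $b_{q'}$ to $b_q$ while fixing the other $b_j$, we see that $w_q\cap P$ is not such a union either. Hence there are two elements of $P$ that are $E^*$-equivalent but not $E_q$-equivalent.

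All elements of $P$ realize the same complete type $p$ over $Bb_1\dots b_{2m}$, since this set consists of at most $2mn$ terms. So every realization of $p$ is $E^*$-equivalent, but not $E_q$-equivalent, to another realization of $p$. Starting from $x$ and applying this successively for $q=2,4,\dots,2m$, we reach an element $y$ such that, for $q\in\{1,\dots,2m\}$, the relation $E_q(x,y)$ holds exactly when $q$ is odd.

Take disjoint open intervals of $I_1$, the $u$-th of which contains $b_{2u-1}$ and $b_{2u}$, for $u=1,\dots,m$. They form an $m$-array over $B$, and $(x,y)$ $n$-cuts each of them.
\end{proof}

The second lemma is the exchange argument. If a relation can be read from any $r$ terms of a sequence but not from $r-1$, then two sequences that share $r-1$ terms can disagree about it. Passing from one to the other forces cuts.

\begin{lemma}\label{lem:exchange}
Let $I=(a_i)_{i\in\Q}$ be a sequence of elements that is indiscernible over a finite set $B$, and let $r\geq 2$. Let $E\subseteq\CC^2$, and let $\theta$ be a formula over $B$ such that $\theta(y;a_{i_1},\dots,a_{i_r})$ defines $E$ whenever $i_1<\dots<i_r$. Suppose $E$ is not definable over $Ba_1\dots a_{r-1}$.

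Then some triple makes $\lfloor\frac12\log r\rfloor$ cuts within $|B|+r$. If $M$ is stable, some triple makes at least $(r-1)/2$ cuts within $|B|+r$.
\end{lemma}

\begin{proof}
Choose an automorphism that fixes $Ba_1\dots a_{r-1}$ and moves $E$. Let $I'=(a'_i)_{i\in\Q}$ and $E'$ be the images of $I$ and $E$, so $a'_i=a_i$ for $i=1,\dots,r-1$. Fix a pair $y$ in the symmetric difference of $E$ and $E'$, and color each $r$-tuple $Q$ by the truth value of $\theta(y;Q)$. The increasing tuples from $I$ all have one color, and the increasing tuples from $I'$ all have the other.

For integers $0\leq g\leq r-1$, put $z_g=a_{g+1/2}$ and $z'_g=a'_{g+1/2}$. Given integers $0\leq g<l\leq h\leq r-1$, consider the $r$-tuple
\[
Q=(a_1,\dots,a_g,\;z_g,\;a_{g+1},\dots,a_{l-1},\;a_{l+1},\dots,a_h,\;z'_h,\;a_{h+1},\dots,a_{r-1}).
\]
It can be modified in two ways.
\begin{enumerate}
\item[(L)] Replace $(z_g,a_{g+1},\dots,a_{l-1})$ by $(a_{g+1},\dots,a_l)$. This shifts terms of $I$ inside the interval $(g+\frac14,l+\frac14)$, and the result is an increasing tuple from $I'$.
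\item[(R)] Replace $(a_{l+1},\dots,a_h,z'_h)$ by $(a_l,\dots,a_h)$. This shifts terms of $I'$ inside the interval $(l-\frac14,h+\frac34)$, and the result is an increasing tuple from $I$.
\end{enumerate}
The two results have different colors, so one of the modifications changes the color of $Q$.

Say $h$ is \emph{left-active} on an open interval $J$ if, for some $g$ and $l$, modification (L) changes the color and its interval lies in $J$. Say $g$ is \emph{right-active} on $J$ if, for some $l$ and $h$, the same holds for (R).

Let $D=\lfloor\frac12\log r\rfloor$. We bisect the set $\{0,\dots,4^D-1\}$ repeatedly. Suppose the current set is $\{g_0,\dots,g_1\}$ and its upper half begins at $l$. If every $h$ in the upper half is left-active on $(g_0+\frac14,l+\frac14)$, we record this interval and pass to the upper half. Otherwise, take $h$ in the upper half that is not. For each $g$ in the lower half, (R) must then change the color for $(g,l,h)$. So every $g$ in the lower half is right-active on $(l-\frac14,g_1+\frac34)$. We record this interval and pass to the lower half.

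After $2D$ steps a single index $j$ remains. The intervals recorded at steps of the same kind are pairwise disjoint, and one kind occurs at least $D$ times. Suppose it is the first, so $j$ is left-active on $D$ disjoint intervals. The parts of $I$ in these intervals form a $D$-array over the set consisting of $B$ and those of $a_1,\dots,a_{r-1}$ that lie outside them. The triple $(y,z'_j)$ $r$-cuts each sequence of this array. If it is the second kind, the same holds with $I'$ and $(y,z_j)$.

Now suppose $M$ is stable. Then $I$ and $I'$ are indiscernible sets over $B$, so all tuples of distinct terms of $I$ have one color and all tuples of distinct terms of $I'$ have the other. Choose $Z\subset I$ and $Z'\subset I'$, each of size $r-1$ and disjoint from $\{a_1,\dots,a_{r-1}\}$. For $z\in Z$, $z'\in Z'$ and $1\leq l<r$, consider
\[
(a_1,\dots,a_{l-1},z,a_{l+1},\dots,a_{r-1},z').
\]
Replacing $z$ by $a_l$ gives a tuple from $I'$, and replacing $z'$ by $a_l$ gives a tuple from $I$. So one of the two replacements changes the color.

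Suppose the first does so for at least half of the triples $(z,z',l)$; the other case is the same with the roles of $I$ and $I'$ exchanged. Then for some $z'$, it does so for at least half of the pairs $(z,a_l)$. By K\"onig's theorem, at least $(r-1)/2$ of these pairs are pairwise disjoint. Re-enumerate the indiscernible set $I$ so that these pairs lie in disjoint open intervals, each containing no other member of $\{a_1,\dots,a_{r-1}\}$. As before the intervals form an array, and $(y,z')$ $r$-cuts each of them.
\end{proof}

\begin{proposition}\label{prop:unbounded}
Suppose $M$ does not have bounded frames. Then for arbitrarily large $N$, some triple makes at least $\frac15\log N$ cuts within $N$. If $M$ is stable, $\frac15\log N$ may be replaced by $N^{1/5}$.
\end{proposition}

\begin{proof}
Take a $k$-frame of dimension one over $\emptyset$ whose size $n$ is large. If $k\geq\sqrt n/5$, apply Lemma~\ref{lem:many} with $m=k$. It gives a tuple of length at most two, and hence a triple, making $k$ cuts within $N=n^2$. This suffices for both statements.

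Suppose $k<\sqrt n/5$. Let $v=v_{[0,1]^k}$, and let $S$ be a carrier of cardinality $n$. The indices $0$ and $1$ divide the array into $3k$ open intervals. One of these, say $I$, contains $r_0\geq(n-2k)/3k\geq\sqrt n$ positions of $S$. Reindex $I$ by $\Q$, and let $B$ be the set of terms in the remaining positions of $S$. Then $v\in W(BI)$, but by minimality $v$ is not algebraic over $B$ together with fewer than $r_0$ terms of $I$.

Let $E$ be the equivalence relation of lying in the same conjugates of $v$ over $BI$. It has finitely many classes and is definable over $BI$. Let $r$ be least such that $E$ is definable over $B$ and $r$ terms of $I$. Since $v$ is a union of $E$-classes, $v$ is algebraic over any set over which $E$ is definable. Hence $r\geq r_0$, and so $|B|\leq r^2$.

By (F1), every order-preserving permutation of $I$ is induced by an automorphism fixing $B$ and $v$, and such an automorphism fixes $E$. So a single formula over $B$ defines $E$ from every increasing $r$-tuple of $I$. Lemma~\ref{lem:exchange} now gives the conclusion with $N=2r^2$.
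\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
Suppose first that $M$ has bounded frames, and let $e$ be as in Proposition~\ref{prop:bounded}. Then $s(n)=O(n^e)$, and $e\geq1$ because $s(n)\geq n$. By Lemma~\ref{lem:count}, the cut rank $d$ is at most $e$. Apply Lemma~\ref{lem:many} to an $e$-frame with $m=2d+1$. Its second alternative is excluded by Lemma~\ref{lem:add}, so $d=e$. Lemma~\ref{lem:count} gives $s(n)=\Omega(n^d)$, and (1) holds.

Suppose now that $M$ does not have bounded frames. By Proposition~\ref{prop:unbounded} and Lemma~\ref{lem:add}, the cut rank is infinite. By Lemma~\ref{lem:count}, $s(n)$ then exceeds every power of $n$. Next let $N$ be large, and suppose a triple makes $k$ cuts within $N$. Lemma~\ref{lem:count} with $m=N^2$ gives $s_3(7N^4)\geq N^{2k}$. For $n=N^5$, this yields
\[
s(n)\geq N^{2k/3}=n^{2k/15}.
\]
By Proposition~\ref{prop:unbounded}, there are infinitely many such $n$ with $k\geq\frac1{25}\log n$, and with $k\geq n^{1/25}$ if $M$ is stable. So (2) holds.
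\end{proof}

\section{The spectrum of factorial growth rates}

In this section, we convert the count of types into a count of $n$-sets. The obvious upper bound $s(n)^n$ counts ordered tuples, and the following lemma removes the unwanted factor of $n!$.

\begin{lemma}\label{lem:upper}
For every $n$, we have $f_M(n)\leq\binom{s(n)+n-1}{n}$.
\end{lemma}

\begin{proof}
For each $j$, fix a linear order on the $j$-types over $\emptyset$. Given a tuple $\bar a=(a_1,\dots,a_j)$, order the $1$-types $\tp(b/\bar a)$ lexicographically by
\[
\big(\tp(b),\ \tp(a_1b),\ \dots,\ \tp(a_1\dots a_jb)\big).
\]
Let $\pi(b/\bar a)\in\{1,\dots,s(j)\}$ be the place of $\tp(b/\bar a)$ in this order. Then $\tp(\bar a)$ and $\pi(b/\bar a)$ determine $\tp(\bar ab)$. Restriction of types to an initial segment of $\bar a$ is surjective and weakly increasing, so $\pi(b/\bar a)$ cannot decrease when $\bar a$ is extended.

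Enumerate a given $n$-set greedily, taking $a_{j+1}$ to minimize $\pi(\,\cdot\,/a_1\dots a_j)$ among the remaining elements. Let $p_j$ be this minimum. Then
\[
p_j\leq\pi(a_{j+2}/a_1\dots a_j)\leq\pi(a_{j+2}/a_1\dots a_{j+1})=p_{j+1}.
\]
So $(p_0,\dots,p_{n-1})$ is a non-decreasing sequence in $\{1,\dots,s(n)\}$. It determines $\tp(a_1\dots a_n)$, and hence the orbit of the set.
\end{proof}

\begin{lemma}\label{lem:lower}
If $m\leq n\leq s(m)$, then $f_M(n)\geq (s(m)-n)^{n-m}/n!$.
\end{lemma}

\begin{proof}
Fix an $m$-tuple of distinct elements over which there are $s(m)$ types. Extend it by $n-m$ new elements realizing pairwise distinct types over it. This gives at least $(s(m)-n)^{n-m}$ orbits of $n$-tuples with distinct entries, and at most $n!$ of them come from the same orbit of $n$-sets.
\end{proof}

The following examples show that the bounds in Theorem~\ref{thm:growth}(1) are sharp.

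\begin{example}\label{ex:orders}
The generic structure with $d$ linear orders has $f_M(n)=(n!)^{d-1}$.
\end{example}

\begin{example}\label{ex:grid}
Let $d\geq2$, and let $M$ be $\N^d$ with an equivalence relation for equality in each coordinate. Then $s(n)=(n+1)^d$, so the cut rank is $d$. We show that $f_M(n)\leq C^n(n!)^{d-1}/(\log n)^{dn}$ for some $C$.

Given an $n$-set, choose a coordinate in which it takes the largest number $m$ of values. Label the values in each other coordinate by elements of $\{1,\dots,m\}$. Pick one point of the set for each value in the chosen coordinate. The projections of these points form a multiset of size $m$ in $\{1,\dots,m\}^{d-1}$, and there are at most $(2m^{d-1})^m/m!$ such multisets. Sorting the multiset labels the values in the chosen coordinate. The remaining points can then be chosen in at most $m^{d(n-m)}/(n-m)!$ ways. Summing over $m$ gives
\[
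f_M(n)\leq d\,3^n\max_{m\leq n}m^{dn-m}/n!.
\]
Write $m=yn/\log n$, so $m^{dn-m}=(n/\log n)^{dn}y^{dn}m^{-m}$. If $y\leq 1$, the last two factors are at most $1$. If $y>1$ and $n$ is large, then $m\geq\sqrt n$, so their product is at most $(y^d2^{-y/2})^n=2^{O(n)}$. The bound follows.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Suppose the cut rank $d$ is finite, so $s(n)=\Theta(n^d)$ by Theorem~\ref{thm:types}. By Lemma~\ref{lem:upper},
\[
f_M(n)\leq (s(n)+n)^n/n!\leq C^n(n!)^{d-1}
\]
for a suitable $C$. The lower bound is trivial if $d=1$. If $d\geq2$, apply Lemma~\ref{lem:lower} with $m=\lceil n/\log n\rceil$. Here $s(m)-n=\Omega((n/\log n)^d)$ and $n^{dm}=2^{O(n)}$, so
\[
f_M(n)\geq 2^{-O(n)}(n/\log n)^{dn}/n!,
\]
as required.

If the cut rank is infinite, apply Lemma~\ref{lem:lower} with $m=\lfloor n/2\rfloor$. It gives
\[
\log f_M(n)\geq \tfrac n2\log s(m)-O(n\log n),
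\]
so each assertion of (2) follows from the corresponding one in Theorem~\ref{thm:types}(2), after decreasing $c$. The last sentence of the theorem is given by Examples~\ref{ex:orders} and~\ref{ex:grid}.
\end{proof}

Recall that $M$ is \emph{monadically NIP} if its theory remains NIP under all expansions by unary predicates. The case $d=1$ now takes the following form.

\begin{corollary}\label{cor:mnip}
The following are equivalent.
\begin{enumerate}
\item $M$ is monadically NIP.
\item $M$ has cut rank $1$.
\item $f_M(n)\leq C^n$ for some $C$.
\end{enumerate}
If they fail, then $f_M(n)\geq n!/(C\log n)^{2n}$ for some $C$.
\end{corollary}

\begin{proof}
By the corrected form of \cite[Theorem 1.1]{BL}, a monadically NIP theory is dp-minimal and has endless indiscernible triviality. The latter means that a sequence without endpoints that is indiscernible over each element of a set is indiscernible over the whole set. Let $(I_1,I_2)$ be an array over $C$ and $x$ an element. By dp-minimality one sequence, say $I_1$, is indiscernible over $Cx$. It is also indiscernible over $I_2$, and therefore over $CxI_2$. So (1) implies (2).

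Theorem~\ref{thm:growth} shows that (2) implies (3), and gives the last sentence. Finally, by \cite[Theorem 1.2]{BL} applied to the Morleyization of $M$, if (1) fails then $f_M(n)\geq\lfloor n/k\rfloor!$ for some $k$. So (3) implies (1).
\end{proof}

\section{Questions}

We do not know the true width of the gap in Theorem~\ref{thm:growth}(2), and we have proved it only for infinitely many $n$. Structures with the independence property and infinite vector spaces over finite fields both have at least exponentially many types, and we know no example in between.

\begin{question}
If $M$ has infinite cut rank, must $s(n)\geq2^{cn}$ for some $c>0$ and all large $n$?
\end{question}

By Lemma~\ref{lem:lower}, a positive answer would extend Macpherson's gap in full to all oligomorphic groups. The main loss in our argument is the logarithm in Lemma~\ref{lem:exchange}. Replacing it by a power of $r$ would give the bound $2^{n^{1+c}}$ without assuming stability.

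Between the two bounds of Theorem~\ref{thm:growth}(1), we expect a hierarchy of iterated logarithms like the one found in \cite{Bra} below exponential growth. It should be realized by products of linear orders and nested equivalence relations.

\begin{conjecture}
Let $\log^{(r)}$ be the $r$-fold iterated logarithm, and put $\log^{(\infty)}n=1$. If $M$ has finite cut rank $d\geq2$, then there are $r_1,\dots,r_d\in\{1,2,\dots,\infty\}$ such that, up to an exponential factor,
\[
f_M(n)=\frac{(n!)^{d-1}}{\prod_{t=1}^d(\log^{(r_t)}n)^n}.
\]
\end{conjecture}

Finally, every reduct of an NIP structure that is homogeneous in a finite relational language has finite cut rank, by the Sauer--Shelah lemma and Theorem~\ref{thm:types}. We do not know how far the converse holds.

\begin{question}
Is every $\omega$-categorical structure of finite cut rank a reduct of a structure that is homogeneous in a finite relational language?
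\end{question}

\begin{thebibliography}{99}

\bibitem{BBW} J. Balogh, B. Bollob\'as and D. Weinreich, \emph{The penultimate rate of growth for graph properties}, European J. Combin. 22 (2001), 277--289.

\bibitem{Bod} B. Bodor, \emph{Structures with not too fast unlabelled growth}, arXiv:2507.16985.

\bibitem{Bra} S. Braunfeld, \emph{Monadic stability and growth rates of $\omega$-categorical structures}, Proc. London Math. Soc. (3) 124 (2022), 373--386.

\bibitem{BL} S. Braunfeld and M. C. Laskowski, \emph{Characterizations of monadic NIP}, Trans. Amer. Math. Soc. Ser. B 8 (2021), 948--970; corrigenda, ibid. 11 (2024), 1226--1232.

\bibitem{Cam} P. J. Cameron, \emph{Oligomorphic permutation groups}, London Math. Soc. Lecture Note Ser. 152, Cambridge University Press, 1990.

\bibitem{Cam2} P. J. Cameron, \emph{Some counting problems related to permutation groups}, Discrete Math. 225 (2000), 77--92.

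\bibitem{CEFN} T. Church, J. S. Ellenberg, B. Farb and R. Nagpal, \emph{FI-modules over Noetherian rings}, Geom. Topol. 18 (2014), 2951--2984.

\bibitem{DMMPT} J. Dreier, N. M\"ahlmann, R. McCarty, M. Pilipczuk and S. Toru\'nczyk, \emph{Neighborhood complexity and radius-1 merge-width in monadically dependent graph classes}, arXiv:2607.10941.

\bibitem{FT} J. Falque and N. M. Thi\'ery, \emph{Classification of P-oligomorphic groups, conjectures of Cameron and Macpherson}, arXiv:2005.05296.

\bibitem{GRS} R. L. Graham, B. L. Rothschild and J. H. Spencer, \emph{Ramsey theory}, 2nd edn, Wiley, 1990.

\bibitem{GH} V. Guingona and C. D. Hill, \emph{On Vapnik--Chervonenkis density over indiscernible sequences}, Math. Log. Q. 60 (2014), 59--65.

\bibitem{Mac} H. D. Macpherson, \emph{Infinite permutation groups of rapid growth}, J. London Math. Soc. (2) 35 (1987), 276--286.

\bibitem{Neu} P. M. Neumann, \emph{The structure of finitary permutation groups}, Arch. Math. 27 (1976), 3--17.

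\bibitem{RTL} D. J. Rose, R. E. Tarjan and G. S. Lueker, \emph{Algorithmic aspects of vertex elimination on graphs}, SIAM J. Comput. 5 (1976), 266--283.

\bibitem{Sim1} P. Simon, \emph{On $\omega$-categorical structures with few finite substructures}, arXiv:1810.06531.

\bibitem{Sim2} P. Simon, \emph{NIP $\omega$-categorical structures: the rank 1 case}, arXiv:1807.07102.

\bibitem{Sim3} P. Simon, \emph{A guide to NIP theories}, Lecture Notes in Logic 44, Cambridge University Press, 2015.

\end{thebibliography}

\end{document}
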